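\documentclass[10pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\Id}{{\rm Id}}
\renewcommand{\div}{\textup{div}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}

\title{How a minimal graph leaves its boundary datum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 49Q05, 35J93}
\keywords{Minimal graphs, boundary regularity, thin obstacle problem, free boundary}

\begin{document}
\begin{abstract}
We prove that $BV$ minimizers of the area in analytic domains of any dimension are continuous outside a set of codimension two in the boundary, and that they can jump on such a set. For analytic data we also prove the rectifiability of the free boundary along which the graph detaches from its datum. The continuity result applies to thin obstacles on curved hypersurfaces.
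\end{abstract}

\maketitle

\section{Introduction}
This paper deals with nonparametric minimal surfaces that are held along a curved hypersurface, either by a thin obstacle or by a Dirichlet condition. For thin obstacles on a hyperplane the solutions are Lipschitz continuous \cite{Giu72}. In the case of zero obstacle, Focardi and Spadaro \cite{FS20} proved their optimal regularity, and showed that the free boundary is rectifiable and has locally finite measure; see Fern\'andez-Real and Serra \cite{FeSe} for the parametric problem. It is observed in \cite{FS20} that non-flat obstacles must be treated in $BV$, and their analysis is left open. The new phenomenon is that the graph can become vertical and detach from the prescribed height.

The same phenomenon is classical for the Dirichlet problem, and we describe it in that setting. Let $\Omega\subset\R^{n+1}$ be a bounded smooth domain, and let $H$ be the sum of the principal curvatures of $\de\Omega$, positive for a ball. Given $g\in C^0(\de\Omega)$, a \emph{solution} is a minimizer $u\in BV(\Omega)$ of
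\begin{equation}\label{e:area}
\mathcal A(v):=\int_\Omega\sqrt{1+|Dv|^2}+\int_{\de\Omega}|v-g|\,d\cH^n .
\end{equation}
Solutions exist, and they are bounded and analytic in $\Omega$ \cite{Giusti}. By the work of Jenkins and Serrin \cite{JS} and Miranda \cite{Mir1}, the datum is attained where $H>0$ and need not be attained where $H<0$. For Lipschitz data, Simon \cite{Si76} proved that $u$ is nevertheless continuous up to $\{H<0\}$, with Lipschitz trace; see Lin \cite{Lin} and Bourni \cite{Bou} for higher regularity. At the zeros of $H$, Simon \cite{Si82} gave a sufficient condition for continuity, together with a counterexample with $C^\infty$ data. Very recently De Lellis, De Philippis and Figalli \cite{DDF} settled the case of analytic data in the plane: the trace is then continuous, and it is $C^1$ away from corner points.

In higher dimensions two questions were, as far as we know, open even for analytic data: whether $u$ is continuous, and how large the interface is along which $u$ detaches from $g$. We answer both.

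We call $x_0\in\de\Omega$ \emph{regular} if, over a neighbourhood of $x_0$, the closure of the graph of $u$ is an analytic manifold bounded by the graph of an analytic function $h$ on $\de\Omega$, and one of the following holds:
\begin{itemize}
\item $h=g$ and $\nabla u$ is bounded;
\item the manifold is tangent to $\de\Omega\times\R$ along its boundary, and $h-g$ vanishes either everywhere or nowhere.
\end{itemize}
The \emph{free boundary} $\Gamma(u)$ is the closed set of points that are not regular.

\begin{theorem}\label{t:main}
Let $\de\Omega$ be analytic. Then,
\begin{itemize}
\item[(i)] there is a compact set $Z\subset\de\Omega$, depending only on $\Omega$ and locally contained in analytic sets of dimension at most $n-2$, such that every solution extends continuously to $\overline\Omega\setminus Z$;
\item[(ii)] if $g$ is analytic, $\Gamma(u)$ is countably $(n-1)$-rectifiable and has locally finite $\cH^{n-1}$ measure in $\{H\neq0\}$.
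\end{itemize}
Moreover,
\begin{itemize}
\item[(iii)] for every $n\ge2$ there are an analytic domain and a polynomial datum whose solutions are discontinuous at all points of an $(n-2)$-dimensional submanifold of $\de\Omega$.
\end{itemize}
\end{theorem}

Thus continuity for analytic data is a planar phenomenon. In $\R^3$ jumps do occur, but only in a finite set determined by the domain.

Items (i) and (iii) come from a higher order version of the Jenkins--Serrin condition, which does not require analyticity. Suppose that $H$ has finite vanishing order $k\ge0$ at $x_0$, and let $H_k$ be its leading Taylor polynomial on $T_{x_0}\de\Omega=\R^n$. Let $\mathcal S_k$ be the set of continuous, nonnegative, subharmonic, $(k+2)$-homogeneous functions $\phi$ on $\R^n$ with $\int_{\Sp}\phi=1$. We set
\begin{equation}\label{e:kappa}
\kappa(x_0):=\sup_{\phi\in\mathcal S_k}\int_{\Sp}H_k\,\phi .
\end{equation}
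Note that $\kappa(x_0)=H(x_0)$ if $H(x_0)\ne0$.

\begin{theorem}\label{t:crit}
Let $H$ have finite vanishing order at $x_0\in\de\Omega$.
\begin{itemize}
\item[(i)] If $\kappa(x_0)>0$, every solution has limit $g(x_0)$ at $x_0$.
\item[(ii)] If $H\le0$ near $x_0$, every solution has a limit at $x_0$.
\item[(iii)] If $\kappa(x_0)<0$, there is a polynomial datum that is not attained at $x_0$. Unless $H\le 0$ near $x_0$, the corresponding solutions are discontinuous at $x_0$.
\end{itemize}
\end{theorem}

For instance, at a saddle $H_2=\alpha y_1^2-y_2^2$ jumps can occur if $0<\alpha<17-12\sqrt2$ and cannot occur if $\alpha>17-12\sqrt2$ (Proposition~\ref{p:saddle}). We do not decide the borderline case $\kappa(x_0)=0$, nor whether the measure of $\Gamma(u)$ stays finite up to $\{H=0\}$.

For thin obstacles we obtain the following consequence. The functional below is the usual relaxation \cite{CDLP}, and $v^\pm$ are the two traces of $v$ on $\Sigma$.

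\begin{corollary}\label{c:thin}
Let $\Sigma$ be a connected analytic hypersurface dividing a ball $B\subset\R^{n+1}$ into two open sets $\Omega^\pm$, and let $\psi\in C^0(\Sigma)$. Let $u$ be a bounded local minimizer in $BV(B)$ of
\[
\int_B\sqrt{1+|Dv|^2}+2\int_\Sigma\big(\psi-\max\{v^+,v^-\}\big)_+\,d\cH^n .
\]
Then $u|_{\Omega^\pm}$ extend continuously to $\Sigma\setminus Z$, where $Z$ is relatively closed, depends only on $\Sigma$, and is locally contained in analytic sets of dimension at most $n-2$.
\end{corollary}

Let us describe the proofs. As in \cite{Si76,Lin,DDF}, we view the surface as a graph over the wall $\de\Omega\times\R$. It then solves an obstacle problem with forcing term $-H$, and a jump of $u$ is a vertical segment in the free boundary of that problem. In Section~\ref{s:attain} we show by duality that the sign of $\kappa$ decides whether the contact set can contain a vertical segment. In Section~\ref{s:cont} we exclude such segments from the free boundary when $H\le0$. To do so we compare the distance from the wall with a geometric mean of the vertical Jacobi field and of a weight adapted to $H_k$. The examples are in Section~\ref{s:ex}; their mechanism resembles the persistence of acute corners in Hele-Shaw flows \cite{KLV}.

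In Section~\ref{s:free} we study $\Gamma(u)$. We subtract the Cauchy--Kovalevskaya solution that is tangent to the wall along the datum (cf.\ \cite{FSV} for the one-phase problem). The difference has an almost monotone frequency, by a cancellation of the kind found by Figalli and Serra \cite{FiSe} at interior singular points of the obstacle problem. We conclude by induction on the frequency, following the scheme of Naber and Valtorta \cite{NV} and Focardi and Spadaro \cite{FS18}. At the lowest frequency the errors need not be summable, and there we use directional monotonicity.

\section{Preliminaries}\label{s:prel}
We set $F(p):=\sqrt{1+|p|^2}$ and $\cM V:=\div\, DF(\nabla V)$. The upper and lower limits of $u$ at $x_0\in\de\Omega$ are denoted by $u^*(x_0)$ and $u_*(x_0)$. Near $x_0$ we use coordinates $x=(y,x_{n+1})$ such that
\[
x_0=0,\qquad \Omega=\{x_{n+1}>\varphi(y)\},\qquad \nabla\varphi(0)=0 .
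\]
We regard $H=\cM\varphi$ as a function of $y$, so that $H=H_k+O(|y|^{k+1})$. The height variable is $t$.

If $V(y,t)$ is of class $C^{1,1}$ and $V_\tau:=\varphi+\tau(V-\varphi)$, then
\begin{equation}\label{e:lin}
\cM V-H=\div\big(A\nabla(V-\varphi)\big)=\cL(V-\varphi).
\end{equation}
Here $A:=\int_0^1D^2F(\nabla V_\tau)\,d\tau$ is Lipschitz, and $\cL:=F_{ij}(\nabla V)\de_{ij}+b\cdot\nabla$ with bounded drift $b_l:=\varphi_{ij}\int_0^1F_{ijl}(\nabla V_\tau)\,d\tau$.

\begin{proposition}\label{p:wall}
Let $g(x_0)<t_0\le u^*(x_0)$. Near $(x_0,t_0)$ the subgraph $E:=\{(x,t):x\in\Omega,\ t<u(x)\}$ equals $\{x_{n+1}>U(y,t)\}$, where $U\in C^{1,1}$ and $w:=U-\varphi$ satisfies
\begin{equation}\label{e:wall}
w\ge0,\qquad \cM U=H\chi_{\{w=0\}}\le0,\qquad \de_tw>0\ \text{ in }\{w>0\}.
\end{equation}
Moreover, $w(0,t)=0$ for $t\le u^*(x_0)$, and $(0,t_0)\in\overline{\{w>0\}}$ if $t_0\ge u_*(x_0)$.
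\end{proposition}

\begin{proof}
By the equivalence between the nonparametric and the parametric problem \cite[Chapter 14]{Giusti}, near $(x_0,t_0)$ the set $E$ minimizes the perimeter among subsets of $\Omega\times\R$. The boundary of such a minimizer is $C^1$ near its points on the obstacle \cite{Mir2}. Hence it is the graph of a solution $U$ to the obstacle problem for the area with obstacle $\varphi$, and $U\in C^{1,1}$ by \cite{BK}. Since $E$ is a subgraph, $U$ is nondecreasing in $t$. In $\{w>0\}$ we have $u(y,U(y,t))=t$, so that $\de_tU\ne0$. Finally, $(x_0,t)\in\overline E$ for $t\le u^*(x_0)$, and $\{x_0\}\times[u_*(x_0),u^*(x_0)]$ lies in the closure of the graph of $u$.
\end{proof}

This proof is local. The only property of $g$ that it uses is that $\operatorname{ess\,sup}g<t_0$ near $x_0$.

We say that $w\in C^{1,1}$ is an \emph{axial solution} if it satisfies \eqref{e:wall} near the origin and $w(0,t)=0$ for all small $|t|$. Up to a translation in $t$, Proposition~\ref{p:wall} gives one whenever $g(x_0)<t_0<u^*(x_0)$. By \eqref{e:lin},
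\begin{equation}\label{e:w}
\div(A\nabla w)=-H\chi_{\{w>0\}}\le-H .
\end{equation}
We have $\nabla U=0$ on the axis $\{y=0\}$. Using also the Harnack inequality in balls centred on the axis, we get
\begin{equation}\label{e:growth}
|A-\Id|+|D^2F(\nabla U)-\Id|\le C|y|,\qquad w\le C_1|y|^{k+2}.
\end{equation}

We shall need two elementary lemmas. The second is due to Caffarelli \cite{Caf98}.

\begin{lemma}\label{l:bump}
Let $p:=k+3$ and $\beta(y,t):=(t_+^2-2p|y|^2)_+^p$. Let $\cL=a_{ij}\de_{ij}+b\cdot\nabla$, with $|a-\Id|+\rho|b|$ small in terms of $n$ and $k$. Then $\cL\beta\le C|y|^{2k+4}$ in $\{t\le\rho\}$, and $\cL\beta(0,t)<0$ for $0<t\le\rho$.
\end{lemma}

\begin{proof}
Let $q:=t^2-2p|y|^2$. Then $\Delta q\le2-4p$ and $|\nabla q|^2=4q+(8p+16p^2)|y|^2$. Therefore in $\{\beta>0\}$
\[
\cL\beta=pq^{p-2}\big(q\,\cL q+(p-1)\,a\nabla q\cdot\nabla q\big)\le pq^{p-2}\big(C|y|^2-q\big).\qedhere
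\]
\end{proof}

\begin{lemma}\label{l:pos}
Let $\cJ=\div(a\nabla\,\cdot)$ be uniformly elliptic with Lipschitz coefficients, and let $c>0$. There is $\sigma>0$, depending only on $c$ and on these bounds, with the following property. If $O\subset B_1$ is open and $\Theta\in C^0(\overline O)$ satisfies $\cJ\Theta\le-c$ and $\Theta\ge-\sigma$ in $O$, and $\Theta\ge0$ on $\de O\cap B_1$, then $\Theta\ge0$ in $O\cap B_{1/2}$.
\end{lemma}

\begin{proof}
Given $X_1\in O\cap B_{1/2}$, apply the minimum principle to $\Theta+4\sigma|X-X_1|^2$.
\end{proof}

\section{Attainment of the datum}\label{s:attain}
A function in $\mathcal S_k$ corresponds to a function $\phi\ge0$ on $\Sp$ with
\begin{equation}\label{e:sphere}
\Delta_{\Sp}\phi+(k+2)(k+n)\phi\ge0 ,
\end{equation}
where $\Delta_{\Sp}=0$ if $n=1$. By averaging over rotations close to the identity, we may restrict the supremum in \eqref{e:kappa} to functions that are smooth on $\Sp$.

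\begin{proposition}\label{p:pos}
If $\kappa(x_0)>0$, there are no axial solutions.
\end{proposition}

\begin{proof}
Let $w$ be an axial solution. Choose $\phi\in\mathcal S_k$, smooth on $\Sp$, with $c_0:=\int_{\Sp}H_k\phi>0$. By \eqref{e:sphere}, the function $\phi^*(y):=|y|^{-k-n}\phi(y/|y|)$ is subharmonic in $\R^n\setminus\{0\}$.

Fix a small $\rho$ and a nonnegative $\eta\in C_c^\infty(-\rho,\rho)$ with integral $1$. For $r\ll\rho$ let $\zeta_r(y)$ be a standard cut-off, supported in $\{r\le|y|\le\rho\}$ and equal to $1$ on $\{2r\le|y|\le\rho/2\}$. Testing \eqref{e:w} with $\psi:=\eta\zeta_r\phi^*$ gives
\[
\int w\,\div(A\nabla\psi)\le-\int H\psi=-c_0|\log r|+O(1).
\]
On the other hand, by \eqref{e:growth} the left hand side equals $\int w\eta\zeta_r\Delta\phi^*+O(1)$. Indeed, the terms with derivatives of $\zeta_r$ are $O(|y|^{-n})$ on two dyadic annuli, and the remaining errors are $O(|y|^{1-n})$. The left hand side is thus bounded from below, and we reach a contradiction as $r\downarrow0$.
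\end{proof}

In the opposite case we have an estimate that does not involve the values of $g$ near $x_0$.

\begin{proposition}\label{p:neg}
If $\kappa(x_0)<0$, there are $\rho_0,C>0$, independent of $g$, such that every solution satisfies
\[
u^*(x_0)\ge\inf_{\de\Omega\setminus B_{\rho_0}(x_0)}g-C .
\]
\end{proposition}

The proof has two steps, like the one in \cite{JS}. The first of the following lemmas is the classical step.

\begin{lemma}\label{l:cat}
For all small $\rho$ there is $C(\rho,\Omega)$ such that $u\ge\inf_{\de\Omega\setminus B_\rho(x_0)}g-C$ in $\Omega\setminus \overline B_\rho(x_0)$.
\end{lemma}

\begin{proof}
We prove the corresponding upper bound, which we can then apply to $-u$. Let $x_0=0$, and let $\Psi$ be a catenoid on $\Omega\setminus B_\rho$, with
\[
\xi:=DF(\nabla\Psi)=-\rho^nx/|x|^{n+1},\qquad \min\Psi=\sup_{\de\Omega\setminus B_\rho}g .
\]
Set $\eta:=(u-\Psi)_+$ outside $B_\rho$ and $\eta:=0$ inside. Replacing $u$ by $u-\eta$ creates a jump that costs $\int_{\Omega\cap\de B_\rho}\eta$, and lowers the boundary term by $\int_{\de\Omega}\eta$. Convexity and $\div\,\xi=0$ give, with $\nu$ the outer normal,
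\[
\mathcal A(u)-\mathcal A(u-\eta)\ge\int_{\de\Omega\setminus B_\rho}(1+\xi\cdot\nu)\,\eta\,d\cH^n ,
\]
and the inequality is strict unless $\nabla\eta=0$. Since $|\xi|<1$ outside $\overline B_\rho$, minimality forces $\eta=0$.
\end{proof}

\begin{lemma}\label{l:dual}
If $\kappa(x_0)<0$, there is a nonnegative $(k+2)$-homogeneous $W\in C^2(\R^n)$ such that $H_k+\Delta W\le-c|y|^k$ for some $c>0$.
\end{lemma}

\begin{proof}
For $k=0$ take $W=0$. For $k\ge1$ consider the convex subset of $C^0(\Sp)$ formed by the functions $H_k+\Delta_{\Sp}W+(k+2)(k+n)W$, with $W\ge0$ smooth. If it contains no negative function, the Hahn--Banach theorem gives a probability measure $\nu$ that is nonnegative on all its elements. Then $\int H_k\,d\nu\ge0$, and $\nu$ satisfies \eqref{e:sphere} in the sense of distributions. Averaging $\nu$ over rotations close to the identity, we find $\kappa(x_0)\ge0$.
\end{proof}

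\begin{proof}[Proof of Proposition~\ref{p:neg}]
Let $V:=\varphi+W+\beta$ on $K:=\{|y|\le\rho,\ t\le\rho\}$, with $\beta$ as in Lemma~\ref{l:bump} and $\rho$ small. Then $\de_tV>0$ only where $\beta>0$. At such points \eqref{e:lin} gives
\[
\cM V=H+\cL W+\cL\beta\le-\tfrac c2|y|^k+\cL\beta<0 .
\]

For small $\delta>0$ the point $x(y,t):=(y,V(y,t)+\delta)$ lies in $\Omega$. Since $u$ is bounded, the function $u(x(y,t))-t$ has a minimum $m$ on $K$. Suppose that it is attained at an interior point. There $\de_{n+1}u\,\de_tV=1$, so that both factors are positive. Nearby, the graph of $u-m$ can then be written as $\{x_{n+1}=\tilde U(y,t)\}$ with $\cM\tilde U=0$, and $V+\delta$ touches $\tilde U$ from above. This contradicts $\cM V<0$.

Hence the minimum is attained on $\de K$. As $\beta(0,\rho)>0$, the set $x(\de K)$ lies outside a ball $\overline B_{\rho_0}$ that does not depend on $\delta$. Evaluating at $(y,t)=0$ we get
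\[
u(\delta e_{n+1})\ge\inf_{\Omega\setminus\overline B_{\rho_0}}u-\rho ,
\]
and we conclude by Lemma~\ref{l:cat}.
\end{proof}

\section{Continuity}\label{s:cont}
The next result excludes vertical segments in the free boundary of $w$ when the wall is mean concave.

\begin{proposition}\label{p:cont}
Let $H\le0$ near $x_0$, with finite vanishing order $k$ at $x_0$. Then every axial solution vanishes in a neighbourhood of the origin.
\end{proposition}

Throughout its proof we write $f:=-H\ge0$, and $\cL$ is the operator in \eqref{e:lin} with $V=U$. The first lemma provides a weight that is a strict supersolution in the directions in which $f$ degenerates.

\begin{lemma}\label{l:weight}
There are a smooth $\chi:\Sp\to[1,3]$ and $C_0>0$ such that $\mu(y):=|y|^{k+3}\chi(y/|y|)$ satisfies, near the origin,
\begin{equation}\label{e:mu}
\cL\mu\le-|y|^{k+1}+C_0|y|f .
\end{equation}
\end{lemma}

\begin{proof}
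The set $S:=\{H_k=0\}\cap\Sp$ is compact and negligible. Let $\zeta:\Sp\to[0,1]$ be smooth and equal to $1$ near $S$, and let $\bar\zeta$ be its average. Let $\chi$ have average $2$ and solve $\Delta_{\Sp}\chi=M(\bar\zeta-\zeta)$. If $S$ is empty, simply take $\chi=2$.

We first choose $M$ large, and then the support of $\zeta$ of small measure. Elliptic estimates give $1\le\chi\le3$, and $\Delta\mu\le-2|y|^{k+1}$ in a conical neighbourhood of $S$. There \eqref{e:mu} follows from \eqref{e:growth} and $f\ge0$. Elsewhere it follows from $f\ge c|y|^k$.
\end{proof}

\begin{lemma}\label{l:better}
Near the origin, $w\le C|y|^{k+3}$.
\end{lemma}

\begin{proof}
We work in the cylinder $K:=\{|y|\le\rho,\ |t|\le\rho\}$, and set
\[
\tilde w:=w-\mu-\beta(y,t-\rho/2)-\beta(y,-t-\rho/2).
\]
For small $\rho$, Lemmas~\ref{l:bump} and \ref{l:weight} give $\cL\tilde w\ge f/2$ in $\{w>0\}$. In the same set $v:=\de_tw=\de_tU$ is positive. Differentiating $\cM U=0$ we see that $|\cL v|\le C|\nabla v|$ there.

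Let $\theta:=\min\{1/2,1/(2C_0C_1)\}$. For $\delta>0$ consider
\[
\Theta:=\tilde w_+\,(v+\delta)^{\theta-1}\mu^{-\theta},
\]
which by \eqref{e:growth} tends to $0$ at the axis. Suppose that $\Theta$ has a positive maximum at an interior point of $K$. Put $P:=\nabla\log(v+\delta)$ and $Q:=\nabla\log\mu$, so that $\nabla\log\tilde w=(1-\theta)P+\theta Q$ at that point. Then
\[
0\ge\cL\log\Theta=\frac{\cL\tilde w}{\tilde w}-(1-\theta)\frac{\cL v}{v+\delta}-\theta\frac{\cL\mu}{\mu}+\theta(1-\theta)\,D^2F(\nabla U)(P-Q)\cdot(P-Q).
\]
The second term is at most $C|P|\le C|P-Q|+C/|y|$ in absolute value. Using Young's inequality, \eqref{e:growth} and \eqref{e:mu}, we obtain
\[
\frac{f}{2C_1|y|^{k+2}}\le\frac{f}{2\tilde w}\le-\frac{\theta}{3|y|^2}+\frac{\theta C_0f}{|y|^{k+2}}+\frac C{|y|}+\frac C\theta .
\]
By the choice of $\theta$ this implies $|y|\ge c\theta$. All these constants are independent of $\rho$, so we can fix $\rho<c\theta$. The maximum of $\Theta$ is then attained on $\de K$.

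The function subtracted from $w$ is positive on $\de K$. Hence $\{\tilde w\ge0\}\cap\de K$ is a compact subset of $\{w>0\}$, on which $v$ and $\mu$ are bounded from below. It follows that $\Theta\le C$ in $K$, uniformly in $\delta$.

Now fix $y\ne0$ and let $\omega(t):=w(y,t)/\mu(y)-1$. Letting $\delta\downarrow0$, we have proved that $\omega_+\le C(\omega')^{1-\theta}$ for $|t|\le\rho/2$. If $|t_1|\le\rho/4$ and $\omega(t_1)>0$, then $(\omega^{-\theta/(1-\theta)})'\le-c$ on $[t_1,\rho/2]$. Therefore $\omega(t_1)\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cont}]
Let $w_r:=r^{-k-2}w(r\,\cdot)$, $f_r:=r^{-k}f(r\,\cdot)$ and $m(\sigma):=\sup_{B_\sigma}w_r$. Lemma~\ref{l:better} gives $m(1)\le Cr$. If $H_k(e)\ne0$, then $|\de_e^kf_r|\ge c$ in $B_1$ for small $r$. The one-dimensional sublevel set estimate on lines parallel to $e$ yields
\[
|\{f_r\le\lambda\}\cap B_1|\le C\lambda^{1/(k+1)}\qquad\text{for }0<\lambda\le1 ,
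\]
uniformly in $r$.

Let $1/2\le\sigma<\sigma'\le1$, and let $\bar\sigma$ be their mean. Testing the rescaled equation \eqref{e:w} with a cut-off gives
\[
\int_{B_{\bar\sigma}\cap\{w_r>0\}}f_r\le C(\sigma'-\sigma)^{-2}m(\sigma').
\]
With $\lambda=m(\sigma')^{1/2}$ and $a:=1/(2k+2)$, we deduce that $|\{w_r>0\}\cap B_{\bar\sigma}|\le C(\sigma'-\sigma)^{-2}m(\sigma')^{a}$. Since $w_r$ is a subsolution,
\[
m(\sigma)\le\frac{C}{(\sigma'-\sigma)^{n+1}}\int_{B_{\bar\sigma}}w_r\le\frac{C}{(\sigma'-\sigma)^{n+3}}\,m(\sigma')^{1+a}.
\]
For small $r$, iterating along $\sigma_j=1/2+2^{-j-1}$ gives $m(1/2)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
If $\kappa(x_0)>0$, Propositions~\ref{p:wall} and \ref{p:pos} give $u^*(x_0)\le g(x_0)$. The same applies to $-u$, and (i) follows.

For (ii), suppose that $u_*(x_0)<u^*(x_0)$. Up to a change of sign, there is $t_0>g(x_0)$ strictly between these two values. Proposition~\ref{p:wall} then provides an axial solution with the origin in $\overline{\{w>0\}}$, against Proposition~\ref{p:cont}.

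For (iii), choose a polynomial $g$ with $g\ge0$ on $\de\Omega\setminus B_{\rho_0}(x_0)$ and $g(x_0)<-C$. Then $u^*(x_0)>g(x_0)$ by Proposition~\ref{p:neg}. If $x_0$ is a limit of points where $H>0$, item (i) at those points gives $u_*(x_0)\le g(x_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} (i)]
A compact hypersurface is not minimal, so $H$ has finite vanishing order everywhere. Let $G$ be the open set of points near which $H=\sigma^ke$, with $k\ge0$, $\sigma$ and $e$ analytic, $\nabla\sigma\ne0$ and $e\ne0$. Set $Z:=\de\Omega\setminus G$.

Locally, let $\tilde H$ be the product of the distinct irreducible factors of $H$. Then $Z\subset\{\tilde H=|\nabla\tilde H|=0\}$. Since $\tilde H$ is square-free, this set has dimension at most $n-2$.

At a point of $G$ we have $H_k=cy_1^k$ in suitable coordinates, and two cases occur. If $H\le0$ nearby, we apply Theorem~\ref{t:crit} (ii). Otherwise we may assume that $H_k>0$ in $\{y_1>0\}$. Then a multiple of $(y_1)_+^{k+2}$ shows that $\kappa>0$, and we apply Theorem~\ref{t:crit} (i).
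\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:thin}]
Let $x_0\in\Sigma$, and let $a\le b$ be the lower and upper limits of $u$ at $x_0$ in $B$. Suppose first that $a<b$ and $b>\psi(x_0)$. Near $(x_0,b)$ the subgraph of $u$ minimizes the perimeter without constraints. Its boundary touches that of a small upward translate at $(x_0,b)$. By Simon's strong maximum principle for nested perimeter minimizers \cite{Si87}, the two boundaries coincide near that point. This contradicts the definition of $b$.

Hence either $u$ is continuous at $x_0$, or $b\le\psi(x_0)$. As a function of $v^+$, the density
\[
|v^+-u^-|+2(\psi-\max\{v^+,u^-\})_+
\]
differs from $|v^+-\max\{\psi,u^-\}|$ by a constant. Thus $u|_{\Omega^+}$ locally minimizes \eqref{e:area} with a datum not smaller than $\psi$. If it has no limit at $x_0$, Proposition~\ref{p:wall} applied to $-u$ gives an axial solution with the origin in $\overline{\{w>0\}}$. As in the previous proof, this is impossible outside $Z$. If $H\equiv0$, it is impossible everywhere by \eqref{e:w} and the strong maximum principle. The same argument applies to $\Omega^-$.
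\end{proof}

\section{Discontinuous solutions}\label{s:ex}
At a saddle point the sign of $\kappa$ can be computed explicitly.

\begin{proposition}\label{p:saddle}
Let $n\ge2$, $k=2$, $H_2=\alpha y_1^2-y_2^2$ and $\alpha_*:=17-12\sqrt2$. Then $\kappa<0$ if $\alpha<\alpha_*$, and $\kappa>0$ if $\alpha>\alpha_*$.
\end{proposition}

\begin{proof}
Let $\lambda:=3-2\sqrt2=\tan^2(\pi/8)$ and $W:=(\lambda y_1^2-y_2^2)^2$. Since $\lambda^2=6\lambda-1=\alpha_*$, we have $\Delta W=(12-4\lambda)(y_2^2-\alpha_*y_1^2)$. For $\phi\in\mathcal S_2$, an integration by parts on the sphere gives
\[
\int_{\Sp}H_2\phi=(\alpha-\alpha_*)\int_{\Sp}y_1^2\phi-\frac1{12-4\lambda}\int_{\Sp}W\,\Delta\phi .
\]
The last integral is nonnegative. By the mean value inequality the elements of $\mathcal S_2$ are uniformly bounded on $\Sp$, so that $\int_{\Sp}y_1^2\phi\ge c>0$. This proves the first claim.

For the second, let $\phi$ be a multiple of $\mathrm{Re}(y_1+iy_2)^4$ in the sector $|\arg(y_1+iy_2)|<\pi/8$, and $0$ elsewhere. Then $\Delta\phi$ is supported in $\{W=0\}$, and the last integral vanishes.
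\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} (iii)]
Write $x=(\xi,\zeta)\in\R^2\times\R^{n-1}$ and fix $\alpha\in(0,\alpha_*)$. By the Cauchy--Kovalevskaya theorem there is an analytic $R$ near $\xi=0$, with $R(0)=1$ and $\nabla R(0)=0$, such that
\[
-\cM R+\frac{n-2}{R\sqrt{1+|\nabla R|^2}}=\alpha\xi_1^2-\xi_2^2 .
\]
The left hand side is the mean curvature of the boundary of $\{|\zeta|<R(\xi)\}$. Let $P$ be the Taylor polynomial of degree $4$ of $R^2$. By Sard's theorem there is $M>0$ such that $0$ is a regular value of $P-M|\xi|^6$. Let $\Omega$ be the component of $\{|\zeta|^2<P(\xi)-M|\xi|^6\}$ that contains the origin.

This domain is bounded, analytic and invariant under rotations of $\zeta$. Near the sphere $S:=\{\xi=0,\ |\zeta|=1\}$, which has dimension $n-2$, we have $H=\alpha\xi_1^2-\xi_2^2+O(|\xi|^3)$. By Proposition~\ref{p:saddle} and symmetry, Proposition~\ref{p:neg} holds at all points of $S$ with the same $\rho_0$ and $C$.

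Fix $x_0\in S$ and a polynomial $g$ with $g\ge0$ on $\de\Omega\setminus B_{\rho_0/2}(x_0)$ and $g(x_0)<-C$. Every point of $S$ is a limit of points where $H>0$. Hence, for all $x_1\in S$ close to $x_0$,
\[
u_*(x_1)\le g(x_1)<-C\le u^*(x_1).\qedhere
\]
\end{proof}

The trace of $u$ is also essentially discontinuous at these points. Otherwise the set $\{w=0\}$ of Proposition~\ref{p:wall} would be negligible near $(x_1,u^*(x_1))$. Then $\cM U=0$, and $\de_tU\ge0$ would vanish identically by the strong maximum principle, against \eqref{e:wall}.

\section{The structure of the free boundary}\label{s:free}
From now on $\de\Omega$ and $g$ are analytic. The compact analytic set $\{H=0\}$ has dimension at most $n-1$, so it is rectifiable. Theorem~\ref{t:main} (ii) is therefore a consequence of the following statement.

\begin{theorem}\label{t:free}
Every point of $\{H>0\}$ is regular. Every point of $\{H<0\}$ has a neighbourhood in which $\Gamma(u)$ has finite $\cH^{n-1}$ measure and is covered by countably many $(n-1)$-dimensional Lipschitz graphs.
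\end{theorem}

\subsection{Reduction to a half-space}
Let $H(x_0)\ne0$. By Theorem~\ref{t:crit}, $u$ is continuous up to the boundary near $x_0$. For $U$ as in \eqref{e:wall}, let $\cJ:=\div(D^2F(\nabla U)\nabla\,\cdot)$. In $\{w>0\}$ we have, for every unit vector $e$,
\begin{equation}\label{e:J}
\cJ\de_eU=0,\qquad|\cJ\de_ew|\le C,\qquad\cJ w=-H+O(|\nabla w|).
\end{equation}

If $u(x_0)\ne g(x_0)$, then $H(x_0)<0$ and $x_0$ is known to be regular \cite{Si76,Lin}. We recall the argument, assuming $u(x_0)>g(x_0)$. In a small ball centred at $(0,u(x_0))$, Lemma~\ref{l:pos} applies to $M\de_tw+\eta\de_ew-w$, for $\eta$ small and $M$ large. Hence $\de\{w>0\}$ is a Lipschitz graph $t=h(y)$. By \cite{Caf77,KN} it is analytic, and so is $U$ up to it.

Let now $u(x_0)=g(x_0)$. Bourni \cite{Bou} proved that, for $C^{1,\alpha}$ data, the graph of $u$ together with the part of the wall between $g$ and the trace of $u$ forms a $C^{1,\alpha}$ manifold bounded by the graph of $g$. If its tangent plane at $(x_0,g(x_0))$ is not vertical, then $u=g$ nearby and $u$ is $C^{1,\alpha}$ up to the boundary. In that case $u$ is analytic up to the boundary, and $x_0$ is regular.

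Otherwise the manifold is tangent to the wall. After a change of sign and a translation in $t$, it is locally the graph of a function $U$ on $\{t\ge g(y)\}$, where $g(0)=0$. The function $w=U-\varphi$ satisfies \eqref{e:wall} in $\{t>g(y)\}$ and vanishes on $\{t=g(y)\}$, and $\nabla w(0)=0$. The inequality in \eqref{e:w} and Hopf's lemma force $H(x_0)<0$. By Jensen's boundary estimate \cite{Jen}, $w$ is $C^{1,1}$ up to $\{t=g(y)\}$.

We pass to the coordinates $X=(y,s)$, with $s:=t-g(y)$. We write $B_r^+$ and $B_r'$ for the intersections of $B_r$ with $\{s>0\}$ and $\{s=0\}$. For a small $r_0$ set
\[
\Gamma_0:=\big\{X\in B_{r_0}'\cap\overline{\{w>0\}}:\ \nabla w(X)=0\big\},\qquad\Lambda:=\{s>0,\ w=0\}.
\]
By the discussion above, $\Gamma(u)$ is contained in $\Gamma_0$ near $x_0$, when both are parametrized by $y$.

Let $U_0$ be the analytic solution of $\cM U_0=0$ that has the same Cauchy data as $\varphi$ on $\{s=0\}$. Since $H<0$, we have $U_0-\varphi=s^2\gamma$ with $\gamma>0$ analytic. Set $z:=U-U_0$. If $z$ vanishes near the origin, then $x_0$ is regular, so we assume that it does not. For a new symmetric, Lipschitz and uniformly elliptic matrix $A$, and with $f:=-H>0$, we have
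\begin{equation}\label{e:z}
\div(A\nabla z)=-f\chi_\Lambda\ \text{ in }\{s>0\},\qquad z=0\ \text{ on }\{s=0\},
\end{equation}
\begin{equation}\label{e:zL}
z=-s^2\gamma\quad\text{and}\quad\nabla z=-\nabla(s^2\gamma)\quad\text{on }\Lambda .
\end{equation}
In particular $z\,\div(A\nabla z)\ge0$. Thus $|z|$ is a subsolution and $z$ satisfies Caccioppoli's inequality. We define
\[
m(X,r):=\sup_{B_r^+(X)}|z|,\qquad\eps(X,r):=r^{-2}m(X,r).
\]
We also fix linear maps $T_X$, continuous in $X\in B_{r_0}'$, that preserve $\{s>0\}$ and satisfy $T_XT_X^t=A(X)$. Constants may now depend on $u$.

\subsection{Frequency function}
The frequency yields a uniform doubling inequality.

\begin{proposition}\label{p:doubling}
If $r_0$ is small, then $0<m(X,2r)\le Cm(X,r)$ for all $X\in B_{r_0}'$ and $r\le r_0$.
\end{proposition}

\begin{proof}
We move the base point to the origin and use $T_X$ to normalize $A(0)=\Id$. For a large constant $K$ let
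\[
\varrho^2:=|X|^2(1-Ks),\qquad \vartheta:=A\nabla\varrho\cdot\nabla\varrho,\qquad Y:=\varrho A\nabla\varrho/\vartheta,\qquad d\sigma:=\vartheta|\nabla\varrho|^{-1}d\cH^n .
\]
With all integrals restricted to $\{s>0\}$, define
\begin{align*}
D(r)&:=\int_{\{\varrho<r\}}A\nabla z\cdot\nabla z,& S(r)&:=\int_{\{\varrho<r\}\cap\Lambda}f|z|,\\
Q(r)&:=\int_{\{\varrho=r\}}z^2\,d\sigma,& R(r)&:=\int_{\{\varrho=r\}}(Y\cdot\nabla z)^2\,d\sigma .
\end{align*}
By \eqref{e:zL}, $S\le CD$. In the appendix we show that, for small $r$,
\begin{gather}
\int_{\{\varrho=r\}}z\,Y\cdot\nabla z\,d\sigma=r(D+S),\qquad rQ'=(n+O(r))\,Q+2r(D+S),\label{e:Q}\\
rD'\ge(n-1-Cr)D+\frac2rR-4S .\label{e:D}
\end{gather}
Consider the frequency $I:=rD/Q$ where $Q>0$. The Cauchy--Schwarz inequality gives $RQ\ge r^2(D+S)^2$, and therefore
\[
\frac{rI'}{I}\ge\frac{2r(D+S)^2}{DQ}-\frac{2r(D+S)}{Q}-\frac{4S}D-Cr\ge\frac{2S}{D}\,(I-2)-Cr .
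\]
Hence $e^{Cr}\max\{I,2\}$ is nondecreasing.

Fix a small $\bar r$. For the original base point, $Q(\bar r)>0$, because otherwise \eqref{e:Q} would give $D(\bar r)=0$. By continuity, $Q(\bar r)>0$ and $I(\bar r)\le C$ for all base points in $B_{r_0}'$. It follows that $rQ'/Q$ is bounded, so $Q$ stays positive and is doubling on $(0,\bar r]$. Since $|z|$ is a subsolution, the same holds for $m$.
\end{proof}

\subsection{Blowup profiles}
We next show that the source in \eqref{e:z} is a quadratic error.

\begin{lemma}\label{l:linear}
As $r\downarrow0$, $\eps(X,r)\to0$ uniformly for $X\in\Gamma_0$. Moreover, if $\hat z$ solves $\div(A\nabla\hat z)=0$ in $B_{r/2}^+(X)$ and has the boundary values of $z$, then
\begin{equation}\label{e:quad}
|z-\hat z|\le C\,\eps(X,r)\,m(X,r).
\end{equation}
\end{lemma}

\begin{proof}
Let $X_j\in\Gamma_0$ converge to $X_\infty$, and let $r_j\downarrow0$. Along a subsequence, $r_j^{-2}w(X_j+r_j\,\cdot)$ converges in $C^1_{\rm loc}$ to a nonnegative $C^{1,1}$ solution $w_\infty$ of the obstacle problem with constant coefficients in $\{s>0\}$. It vanishes on $\{s=0\}$, and $\nabla w_\infty(0)=0$. By the standard nondegeneracy estimate, $0\in\overline{\{w_\infty>0\}}$.

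By Shahgholian and Uraltseva \cite{SU}, a nonnegative global solution in the half-space, with zero boundary values and quadratic growth, depends only on $s$. Hence $w_\infty=\gamma(X_\infty)s^2$. This is also the blowup of $U_0-\varphi$, which proves the first claim.

Write $m=m(X,r)$ and $\eps=\eps(X,r)$. Since $z$ is a supersolution, the boundary Lipschitz estimate gives $z\ge-Cms/r$ in $B^+_{r/2}(X)$. By \eqref{e:zL}, $\Lambda\cap B_{r/2}(X)\subset\{s\le\delta\}$ with $\delta:=C\eps r$. By \eqref{e:z} and the comparison principle,
\[
0\le z-\hat z\le C\big(\delta^2-(\delta-s)_+^2\big)\le C\eps m .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:decay}
There is $\theta\in(0,1/4)$ such that $m(X,\theta r)\le\theta^{3/2}m(X,r)$ for all $X\in\Gamma_0$ and all $r$ below a uniform radius.
\end{lemma}

\begin{proof}
Let $r$ be so small that $\eps(X,r)\le\theta^{7/2}$. By \eqref{e:quad} and the boundary $C^{1,3/4}$ estimate for $\hat z$, there is $a\ge0$ such that
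\[
|m(X,\sigma r)-a\sigma|\le C\sigma^{7/4}m(X,r)\qquad\text{for }\sigma=\theta,\ \theta^2 .
\]
If $m(X,\theta r)>\theta^{3/2}m(X,r)$ and $\theta$ is small, it follows that
\[
m(X,\theta^2r)\ge(\theta-C\theta^{5/4})\,m(X,\theta r)>\theta^{3/2}m(X,\theta r).
\]
Iterating, we get $\eps(X,\theta^jr)\to\infty$, against Lemma~\ref{l:linear}.
\end{proof}

Let $\|\cdot\|$ be the norm of $L^2(B_1^+)$. For $X\in\Gamma_0$ we set
\[
z_{X,r}:=\frac{z(X+rT_X\,\cdot)}{\|z(X+rT_X\,\cdot)\|},\qquad N(X,r):=-\log_2\|z_{X,r}(\cdot/2)\| .
\]
By Proposition~\ref{p:doubling}, $N\le d_0$ for some integer $d_0$ and all small $r$. Let $\Pi_d$ be the orthogonal projection onto the $d$-homogeneous harmonic polynomials that vanish on $\{s=0\}$. The previous results have two consequences.

\smallskip
\emph{Compactness.} If $X_j\in\Gamma_0$ and $r_j\downarrow0$, a subsequence of $z_{X_j,r_j}$ converges locally uniformly in $\{s\ge0\}$ to a harmonic polynomial $p$ of degree at most $d_0$, with $\|p\|=1$ and $p=0$ on $\{s=0\}$. This follows from doubling, \eqref{e:quad} and Liouville's theorem. Moreover, iterating Lemma~\ref{l:decay} we see that
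\begin{equation}\label{e:crit}
X_j+r_jT_{X_j}\xi_j\in\Gamma_0,\quad\xi_j\to\xi\qquad\Longrightarrow\qquad\nabla p(\xi)=0 .
\end{equation}

\emph{Approximation.} Using \eqref{e:quad} at a comparable scale and freezing the coefficients, we find that $z_{X,r}$ is within $C(r+\eps(X,r))$, in norm, of a harmonic function $q$ that vanishes on $\{s=0\}$. Since $\Pi_d[q(\cdot/2)]=2^{-d}\Pi_dq$, for $d\le d_0$ and small $r$ we get
\begin{equation}\label{e:drift}
\|\Pi_dz_{X,r}\|\ge\frac12\qquad\Longrightarrow\qquad\left\|\frac{\Pi_dz_{X,r/2}}{\|\Pi_dz_{X,r/2}\|}-\frac{\Pi_dz_{X,r}}{\|\Pi_dz_{X,r}\|}\right\|\le C\big(r+\eps(X,r)\big).
\end{equation}

\subsection{Quadratic profiles}
When $N$ is close to $2$, the errors in \eqref{e:drift} need not be summable over dyadic scales. The next lemma covers this case.

\begin{lemma}\label{l:two}
There are $\eta,r_1>0$ with the following property. Let $X\in\Gamma_0$ and $r\le r_1$ satisfy $\eps(X,r)\ge r^{1/2}$ and $\|z_{X,r}-\Pi_2z_{X,r}\|\le\eta$. Then $\Gamma_0\cap B_{r/4}(X)$ is contained in an $(n-1)$-dimensional $1$-Lipschitz graph.
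\end{lemma}

\begin{proof}
Let $X_j$ and $r_j\downarrow0$ satisfy the hypotheses with $\eta_j\downarrow0$. It suffices to prove the conclusion along a subsequence. Put $m_j:=m(X_j,r_j)$. By compactness we may assume that
\[
m_j^{-1}z(X_j+r_j\,\cdot)\to s\,(e\cdot y+cs),\qquad\text{with } e\in\R^n\setminus\{0\}.
\]
Let $\tau$ range over the unit vectors of $\{s=0\}$ with $\tau\cdot e\ge|e|/2$. All the limits below are uniform in $\tau$. Set
\[
G_j:=\frac{r_j}{m_j}(\de_\tau w)(X_j+r_j\,\cdot),\qquad w_j:=r_j^{-2}w(X_j+r_j\,\cdot).
\]

In the original coordinates $\de_\tau=\tau\cdot\nabla_y+(\tau\cdot\nabla g)\de_t$. Hence \eqref{e:J} gives $|\cJ\de_\tau w|\le C$ in $\{w>0\}$. Denoting by $\cJ_j$ the rescaled operators, in $\{w_j>0\}$ we have
\[
|\cJ_jG_j|\le Cr_j^3/m_j\le Cr_j^{1/2},\qquad\cJ_jw_j\ge c_1>0 .
\]
Furthermore, $G_j=0$ on $\{w_j=0\}$, which includes $\{s=0\}$.

Since $|\de_\tau(s^2\gamma)|\le Cs^2$, the function $G_j$ differs from the corresponding rescaling of $\de_\tau z$ by $O(r_j^{1/2})$. So $G_j$ is bounded in $L^2(B_2^+)$ by Caccioppoli's inequality, and it converges to $(\tau\cdot e)s$ locally uniformly in $\{s>0\}$. The positive and negative parts of $G_j$ are subsolutions up to a bounded error, whence $|G_j|\le Cs$ in $B_1^+$. The convergence is therefore uniform in $B_1^+$.

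By Lemma~\ref{l:linear}, $w_j\le Cs^2+o(1)$. For a fixed large $M$ we thus have $MG_j-w_j\ge-o(1)$ in $B_1^+$. Lemma~\ref{l:pos} now gives
\[
\de_\tau w\ge0\qquad\text{in }B^+_{r_j/2}(X_j)\text{ for large }j .
\]

Suppose that $X^1,X^2\in\Gamma_0\cap B_{r_j/4}(X_j)$ satisfy $(X^2-X^1)\cdot e>|X^2-X^1||e|/2$. For all $X'\in\{s=0\}$ near their midpoint, and all small $s>0$,
\[
w(X^1+se_{n+1})\le w(X'+se_{n+1})\le w(X^2+se_{n+1}).
\]
By Lemma~\ref{l:linear}, both outer terms are comparable to $s^2$. Hence, near the midpoint, $w>0$ in $\{s>0\}$ and $\nabla w=0$ on $\{s=0\}$. There $U$ is analytic up to the boundary and has the Cauchy data of $U_0$, so that $z=0$. This contradicts Proposition~\ref{p:doubling}. Thus no such pair exists, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t:free}}
It remains to estimate $\Gamma_0$. All radii at which $N$ is evaluated will be dyadic.

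\smallskip
\emph{Step 1: choice of the constants.} Let $p$ be a $d$-homogeneous harmonic polynomial that vanishes on $\{s=0\}$, with $\|p\|=1$ and $d\le d_0$. Then $\de_sp$ does not vanish identically on $\{s=0\}$. Since these polynomials form a compact set, each of them satisfies $|\nabla p|\ge c$ on two antipodal caps of radius $c$ in the unit sphere of $\{s=0\}$. By compactness and \eqref{e:crit}, we can fix $\eta$ and $r_1$ so small that Lemma~\ref{l:two} holds and, for $r\le r_1$:
\begin{itemize}
\item[(a)] if $\|z_{X,r}-p\|\le3\eta$, then $X+rT_X\xi\notin\Gamma_0$ whenever $1/2\le|\xi|\le1$ and $\xi/|\xi|$ lies in the caps of $p$.
\end{itemize}

For a harmonic polynomial, the quantity corresponding to $N$ is nondecreasing in the radius. It is strictly increasing unless the polynomial is homogeneous, as one sees by expanding in homogeneous terms. Moreover, by \eqref{e:crit} our limits have no terms of degree less than $2$. By compactness, we can therefore choose first $\delta\in(0,1/4)$, and then $\delta'>0$ and a smaller $r_1$, so that for $r\le r_1$:
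\begin{itemize}
\item[(b)] if $N(X,r)$ and $N(X,r/2)$ are within $\delta$ of an integer $d$, then $\|z_{X,r}-\Pi_dz_{X,r}\|\le\eta$;
\item[(c)] $N(X,r)\ge2-\delta$ and $N(X,r/2)\le N(X,r)+\delta/2$;
\item[(d)] if $N(X,r)$ has distance at least $\delta/2$ from the integers, then $N(X,r/2)\le N(X,r)-\delta'$.
\end{itemize}
By (c) and (d), each of the conditions $N\le d+\delta$ and $N<d-\delta$ persists when the radius is halved. The second one improves to $N\le d-1+\delta$ after $J:=\lceil1/\delta'\rceil$ halvings.

We prove the following claim by induction on $d$. Since $N\le d_0$, the case $d=d_0$ gives the theorem.

\smallskip
\emph{Claim.} Let $r\le r_1$, and let $\mathcal F\subset\Gamma_0$ have diameter at most $r$ and satisfy $N(\cdot,r)\le d+\delta$ on $\mathcal F$. Then $\mathcal F$ is covered by countably many Lipschitz graphs, and $\cH^{n-1}(\mathcal F)\le C_dr^{n-1}$.

\smallskip
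For $d=1$ the set $\mathcal F$ is empty by (c). Let $d\ge2$. For $X\in\mathcal F$, let $r_X$ be the largest dyadic $\rho\le r$ such that
\begin{equation}\label{e:stop}
N(X,\rho/2)<d-\delta,\qquad\text{or}\qquad d=2\ \text{ and }\ \eps(X,\rho)\ge\rho^{1/2}.
\end{equation}
If there is no such radius, set $r_X:=0$.

\smallskip
\emph{Step 2: the scales above $r_X$.} For $\rho\in(r_X,r]$ the hypothesis of (b) holds. The sum of $\rho+\eps(X,\rho)$ over these radii is as small as we wish, provided $r_1$ is small. For $d=2$ this is due to \eqref{e:stop}. For $d\ge3$ it follows from Lemma~\ref{l:linear}, because $N\ge11/4$ makes $\eps(X,\rho)$ decay geometrically.

By (b) and \eqref{e:drift}, there is then a single $d$-homogeneous polynomial $p$ with $\|z_{X,\rho}-p\|\le3\eta$ for all these $\rho$. By (a), there is a double cone $K_X\subset\{s=0\}$, of fixed aperture, such that
\begin{equation}\label{e:cone}
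X'\in\Gamma_0,\quad C_2r_X\le|X'-X|\le r/C_2,\quad X'\ne X\qquad\Longrightarrow\qquad X'-X\notin K_X .
\end{equation}
We split $\mathcal F$ into a bounded number of pieces. We may then assume that its diameter is at most $r/C_2$, and that \eqref{e:cone} holds with one cone for all $X\in\mathcal F$. Let $\pi$ be the orthogonal projection of $\{s=0\}$ along the axis of this cone. The set $\{r_X=0\}$ lies on a Lipschitz graph over the range of $\pi$, and has measure at most $Cr^{n-1}$.

\smallskip
\emph{Step 3: the scale $r_X$.} We show that there is $c_2>0$ such that, if $r_X>0$, the set $\Gamma_0\cap B_{c_2r_X}(X)$ is covered by countably many Lipschitz graphs and has measure at most $Cr_X^{n-1}$.

In the second case of \eqref{e:stop}, this follows from (b), (c) and Lemma~\ref{l:two}. In the first case, $N(X,\rho)\le d-1+\delta$ for $\rho:=2^{-J-1}r_X$. By compactness, $N(X',\rho)\le d-1/2$ for all $X'\in\Gamma_0\cap B_{c\rho}(X)$, provided $c$ and $r_1$ are small. Hence $N(X',2^{-J}\rho)\le d-1+\delta$, and we apply the claim for $d-1$.

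\smallskip
\emph{Step 4: covering.} By Vitali's lemma there are points $X_i\in\mathcal F$, with radii $\rho_i:=r_{X_i}>0$, such that the balls $B_{c_2\rho_i}(X_i)$ cover $\{r_X>0\}$ and the balls $B_{c_2\rho_i/5}(X_i)$ are disjoint.

Call $i\ne j$ neighbours if $|X_i-X_j|<C_2\min\{\rho_i,\rho_j\}$. By disjointness, neighbours have comparable radii, and each index has a bounded number of them. So we can split the indices into a bounded number of classes, none of which contains two neighbours. If $i\ne j$ are in the same class, \eqref{e:cone} applied at the point with the smaller radius gives
\[
|\pi(X_i-X_j)|\ge c|X_i-X_j|\ge c'(\rho_i+\rho_j).
\]
Therefore $\sum_i\rho_i^{n-1}\le Cr^{n-1}$. Together with Steps 2 and 3, this proves the claim.\qed

\appendix
\section{Variation formulas}
We prove \eqref{e:Q} and \eqref{e:D}, keeping the notation of Proposition~\ref{p:doubling}. The computations follow Garofalo and Lin \cite{GL}. The factor $1-Ks$ plays the role of the change of variables of Adolfsson and Escauriaza \cite{AE}.

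Since $A$ is Lipschitz and $A(0)=\Id$, we have
\[
\vartheta=1+O(|X|),\qquad DY=\Id+O(|X|),\qquad\div(A\nabla\varrho)=n/\varrho+O(1),\qquad Y\cdot\nabla\varrho=\varrho .
\]
The first identity in \eqref{e:Q} is the divergence theorem for $zA\nabla z$. The second follows by differentiating $Q(r)=\int_{\{\varrho<r\}}\div(z^2A\nabla\varrho)$.

For \eqref{e:D}, note that $\varrho\nabla\varrho=(1-Ks)X-\frac K2|X|^2e_{n+1}$. Moreover $AX\cdot e_{n+1}\le s+C_A|X|^2$, where $C_A$ is the Lipschitz constant of $A$. With $K=4C_A$ we obtain, near the origin,
\begin{equation}\label{e:Y}
Y\cdot e_{n+1}\le(1+C|X|)\,s .
\end{equation}
Let $\mathsf e:=A\nabla z\cdot\nabla z$. We integrate over $\{\varrho<r,\ s>0\}$ the Rellich identity
\[
\div\big(\mathsf e\,Y-2(Y\cdot\nabla z)A\nabla z\big)=(n-1+O(|X|))\,\mathsf e+2f\chi_\Lambda\,Y\cdot\nabla z .
\]
The flux through $\{\varrho=r\}$ is $rD'-2R/r$. On $\{s=0\}$ the gradient of $z$ is normal, so the outward flux has density $\mathsf e\,Y\cdot e_{n+1}$, which is nonpositive by \eqref{e:Y}. On $\Lambda$, by \eqref{e:zL} and \eqref{e:Y},
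\[
Y\cdot\nabla z=-2s\gamma\,Y\cdot e_{n+1}-s^2\,Y\cdot\nabla\gamma\ge-(2+C|X|)\,|z| .
\]
Hence $rD'-2R/r\ge(n-1-Cr)D-(4+Cr)S$. Since $S\le CD$, \eqref{e:D} follows.

\end{document}
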